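\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbf P}
\newcommand{\CS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remarks*}{Remarks}
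\numberwithin{equation}{section}

\title[Simple quotients of random groups]{Simple quotients of random groups\\ and a geometric sieve over finitely generated rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the finite simple quotients of bounded Lie rank of a group with $k$ generators and $r\geqslant k$ long random relators, over all finite fields at once. This extends the law that Dunfield and Thurston found for one simple group at a time. The main tool is a geometric sieve for random walks on matrix groups over finitely generated rings of arbitrary dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Finite quotients of random groups}
Let $F$ be a free group of rank $k\geqslant2$. Fix a symmetric probability measure $\mu$ on $F$ whose support $\Sigma$ is finite, contains $1$ and generates $F$. The basic example is the uniform measure on $\{1,x_1^{\pm1},\dots,x_k^{\pm1}\}$. Let $w_1,\dots,w_r$ be independent words with law $\mu^{*n}$, and put
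$$\Gamma_n:=F/\langle\!\langle w_1,\dots,w_r\rangle\!\rangle .$$
We keep $k$ and $r$ fixed and let $n\to\infty$. The presentation is \emph{balanced} if $r=k$.

For a non-abelian finite simple group $S$, let $N_S(\Gamma)$ be the number of normal subgroups of $\Gamma$ with quotient $S$. Put $h(S):=N_S(F)$, so that $h(S)\leqslant|S|^{k-1}$. For fixed $S$, the variable $N_S(\Gamma_n)$ converges to a binomial variable with parameters $h(S)$ and $|S|^{-r}$. Dunfield and Thurston \cite[\S3]{DT} made this computation for balanced presentations, in order to show that random $3$-manifold groups have many more finite quotients than random groups. More generally, the profinite completion of $\Gamma_n$ converges weakly to the quotient $\Gamma_\infty$ of $\widehat F$ by $r$ Haar-random relators; see \cite[\S4]{DT} and the work of Liu and Wood \cite[\S14]{LW}.

These results involve finitely many finite groups at a time. When $r\geqslant k$, the means $h(S)|S|^{-r}$ have a finite sum over all $S$, and one is led to the following problem.

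\begin{question}\label{q}
Let $r\geqslant k$. For which infinite families $\mathcal T$ of non-abelian finite simple groups is it true that
\begin{equation}\label{eq:product}
\lim_{n\to\infty}\Prob(\Gamma_n\text{ has no quotient in }\mathcal T)=\prod_{S\in\mathcal T}\bigl(1-|S|^{-r}\bigr)^{h(S)}\,?
\end{equation}
\end{question}

To our knowledge this was open even for the family $\{\PSL_2(\F_p)\}$, for every $r$. A word of length $n$ takes only $e^{O(n)}$ values, so it cannot equidistribute in larger groups, however well their Cayley graphs expand. For each $n$, all but finitely many members of the family are of this kind.

Two earlier results come closest. Kozma and Lubotzky \cite{KL} show that if the number of relators is a large power of $n$, then with high probability every linear image of a given degree, over any field, has order at most $2$. This excludes simple quotients of bounded rank, but it needs $r\to\infty$. Becker, Breuillard and Varj\'u (see \cite[Theorem 6.5]{BG}) keep $r$ fixed and, under the Generalized Riemann Hypothesis, describe the Zariski dense representations of $\Gamma_n$ in characteristic zero. This leaves out the isolated representations that exist modulo a single large prime.

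\subsection{Results}
Let $\CS_\ell$ be the set of non-abelian finite simple groups which either have order at most $\ell$, or are of Lie type with ambient algebraic group of rank at most $\ell$. Twisted groups, including those of Suzuki and Ree, are allowed. We prove \eqref{eq:product} for every family of bounded rank.

\begin{theorem}\label{thm:main}
Let $r\geqslant k\geqslant2$ and $\ell\geqslant1$. There is $\theta>0$ such that, uniformly in $n\geqslant1$ and $y\geqslant2$,
\begin{equation}\label{eq:tail}
\Prob\bigl(\Gamma_n\text{ has a quotient }S\in\CS_\ell\text{ with }|S|>y\bigr)\ll\frac1{y^{\,r-k+2/3}\log y}+\exp(-n^\theta).
\end{equation}
The family $(N_S(\Gamma_n))_{S\in\CS_\ell}$ converges in total variation to a family of independent binomial variables with parameters $h(S)$ and $|S|^{-r}$. In particular \eqref{eq:product} holds for every $\mathcal T\subset\CS_\ell$, and the limit is positive.
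\end{theorem}

Passing to subgroups of bounded index produces no large simple quotients either.

\begin{theorem}\label{thm:index}
Let $r\geqslant k\geqslant2$ and $\ell,J\geqslant1$. There is $\theta>0$ such that, uniformly in $n\geqslant1$ and $y\geqslant2$, the probability that some subgroup of index at most $J$ in $\Gamma_n$ has a quotient $S\in\CS_\ell$ with $|S|>y$ is $O(y^{-1/2}+\exp(-n^\theta))$.
\end{theorem}

Let $\Gamma^{(\ell)}$ be the inverse limit of the finite quotients of $\Gamma$ whose composition factors are cyclic or belong to $\CS_\ell$. For profinite $\Gamma$ we use continuous quotients. The next result is a non-abelian Cohen--Lenstra law for $\Gamma_n$ that involves all primes and all finite fields.

\begin{theorem}\label{thm:CL}
Let $r>k\geqslant2$ and $\ell\geqslant1$. For every finite group $Q$,
$$\lim_{n\to\infty}\Prob\bigl(\Gamma_n^{(\ell)}\cong Q\bigr)=\Prob\bigl(\Gamma_\infty^{(\ell)}\cong Q\bigr).$$
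For the trivial group the limit is $\prod_{i=r-k+1}^r\zeta(i)^{-1}\prod_{S\in\CS_\ell}(1-|S|^{-r})^{h(S)}$.
\end{theorem}

\begin{remarks*}\hfill
\begin{enumerate}
\item For $S=\PSL_2(\F_p)$ we have $h(S)\asymp|S|^{k-1}$ by \cite{Hall}. So the first term in \eqref{eq:tail} has the right order. It also follows that for $r<k$ the number of such quotients tends to infinity in probability. The condition $r\geqslant k$ is therefore sharp.
\item A second term is needed in \eqref{eq:tail}, since all relators are trivial with probability at least $\mu(1)^{rn}$.
\item All three theorems are unconditional. We prove nothing about families of unbounded rank, such as the alternating groups.
\end{enumerate}
\end{remarks*}

\subsection{A general strategy}
Subgroups of bounded index are handled through the following groups.

\begin{definition}
Let $S$ be a simple group of Lie type of rank at most $\ell$. A group $M$ is \emph{$J$-admissible of type $S$} if $S^s\subset M\subset\Aut(S^s)$ for some $s\geqslant1$, the group $M$ permutes the $s$ factors transitively, and $[M:S^s]\leqslant J$. In particular $s\leqslant J$.
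\end{definition}

We sort these groups by the size of $S$. Groups of bounded order give the main term. For intermediate groups, those with $\log|S|\leqslant n^\theta$, the relators are equidistributed because the diameter is polylogarithmic, and a first moment suffices.

For very large groups we use geometry. A surjection $F\to M$ is a closed point of a scheme over $\Z$ that parametrises representations of $F$ in an algebraic group $H$. After conjugation it lies in a subscheme of absolute dimension at most $k\dim H-1$, while the relators impose $r\dim H$ equations. The system is thus overdetermined over $\Z$. Our task is to show that it usually has no solution with large image in any characteristic.

\subsection{The geometric sieve over finitely generated rings}
The sieve of Ekedahl \cite{Ek}, developed by Poonen \cite{Po} and Bhargava \cite{Bh}, shows that a lattice point in a large box rarely satisfies two independent equations modulo a large prime. We replace $\Z$ by a ring of dimension $e$, two equations by more than $e$ equations, and the box by a random walk.

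Fix a group $\Lambda$ with a finitely supported probability measure $\nu$, and let $\gamma_n$ have law $\nu^{*n}$. Fix a finitely generated commutative ring $A$, a homomorphism $\rho:\Lambda\to\SL_d(A)$, and a tuple $\pi=(\pi_1,\dots,\pi_g)$ of integer polynomials in the matrix entries. For a prime ideal $\p$ of $A$, write $k(\p)$ for the fraction field of $A/\p$ and $\rho_\p$ for the reduction of $\rho$.

\begin{definition}
The prime $\p$ is \emph{$(m,T)$-diffuse} if, for every $a\in\Lambda$ and every non-zero $\Phi\in k(\p)[Y_1,\dots,Y_g]$ of degree at most $T$,
$$\Prob\bigl(\Phi(\pi(\rho_\p(a\gamma_m)))=0\bigr)\leqslant1/T.$$
\end{definition}

\begin{theorem}\label{thm:sieve}
Assume that $A$ has Krull dimension at most $e$, where $e<g$. There are $C,c>0$, depending only on the data fixed above, such that for all $m,T\geqslant1$ and $n\geqslant(e+1)m$,
$$\Prob\bigl(\rho_\p(\gamma_n)=1\text{ for some $(m,T)$-diffuse prime }\p\bigr)\leqslant Cn^CT^{-c}.$$
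\end{theorem}

No sum over primes occurs in the proof. We cut the walk into $e+1$ pieces, and use each piece to confine $\p$ to a closed subset of smaller dimension. The new equation is a polynomial that vanishes on many independent samples of the rest of the walk. Interpolation through a random sample is borrowed from the degree reduction of Guth and Katz \cite{GK}. Lowering the dimension step by step, with B\'ezout's theorem to count components, is also the scheme of \cite{KL}, where each step uses many new relators.

\subsection{Non-concentration in finite groups of Lie type}
To apply the sieve we must show that surjections onto large admissible groups are diffuse. For a split adjoint semisimple group $G$ over $\Z$, let $H:=G\rtimes\Pi$, where $\Pi$ is the group of automorphisms of the Dynkin diagram. Then $H(K)=\Aut(G_K)$ for every algebraically closed field $K$. We fix a closed embedding $H\subset\SL_d$ over $\Z$, and embed $H^r$ block-diagonally in $\SL_{dr}$.

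\begin{theorem}\label{thm:escape}
Given $\mu,r,\ell,J$, there are $c>0$ and a finite set of such groups $G$ with the following property. Let $M$ be $J$-admissible of type $S$, with $S$ of characteristic $p$ and $|S|$ large enough, and let $K=\overline{\F}_p$. Then for some $G$ in the set there is an embedding $M\subset H(K)$ such that
$$\Prob\bigl((\varphi(u_1),\dots,\varphi(u_r))\in V\bigr)\ll\deg V\cdot\bigl(|S|^{-c}+\exp(-m^c)\bigr)$$
for every surjection $\varphi:F\to M$, every $m\geqslant1$ and every closed $V\subset H^r_K$ with $\dim V<r\dim G$. Here $u_1,\dots,u_r$ are independent with law $\mu^{*m}$.
\end{theorem}

Uniform bounds of this kind for infinite Zariski dense subgroups are due to Becker and Breuillard \cite{BB}. We need finite groups, all their generating tuples, and varieties of very large degree.

\subsection{Structure of the paper}
Section \ref{se:small} contains the estimates that come from equidistribution. In Section \ref{se:large} we treat very large groups and deduce Theorems \ref{thm:main}--\ref{thm:CL} from Theorems \ref{thm:sieve} and \ref{thm:escape}. The latter two are proved in Sections \ref{se:sieve} and \ref{se:escape}, which are independent of each other.

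\subsection{Notation and conventions}
Outside Section \ref{se:sieve}, implied constants may depend on $k,\mu,r,\ell,J$ and on a chosen exponent $\theta$. They never depend on $S$, on the characteristic or on a surjection.

The degree of a closed set of matrices is the sum of the degrees of its irreducible components in the affine space of all matrices. It is invariant under translation. We use three standard facts (see \cite{He}):
\begin{itemize}
\item $\deg(V\cap V')\leqslant\deg V\deg V'$;
\item $V$ is the zero set of polynomials of degree at most $\deg V$;
\item the zero set in $V$ of any family of polynomials of degree at most $D$, where $D\geqslant1$, has degree at most $D^{\dim V}\deg V$.
\end{itemize}

We also use the \emph{product theorem} of Pyber--Szab\'o \cite[Theorem 2]{PS} and Breuillard--Green--Tao \cite{BGT}. It gives $\varepsilon=\varepsilon(\ell)>0$ such that every generating set $X$ of a simple group $S$ of Lie type of rank at most $\ell$ satisfies $X^3=S$ or $|X^3|\geqslant|X|^{1+\varepsilon}$. Iterating, we get
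\begin{equation}\label{eq:growth}
|X^{3^i}|\geqslant\min\bigl(|S|,2^{(1+\varepsilon)^i}\bigr)\qquad(i\geqslant0).
\end{equation}

\section{Equidistribution and groups of moderate size}\label{se:small}
In \S\ref{se:adm} we reduce to admissible quotients, and in \S\ref{se:inter} we count those of intermediate size. In \S\ref{se:cyclic} we treat cyclic quotients, which matter only for Theorem \ref{thm:CL}.

\subsection{Admissible quotients}\label{se:adm}

\begin{lemma}\label{le:adm}
Let $S$ be simple of Lie type of rank at most $\ell$.
\begin{enumerate}
\item Suppose that $|S|>J!$ and that a subgroup of index at most $J$ in a group $\Gamma$ maps onto $S$. Then $\Gamma$ has a $J!$-admissible quotient of type $S$.
\item There are $(\log|S|)^{O(1)}$ groups that are $J$-admissible of type $S$.
\item Every connected Cayley graph of such a group has diameter $(\log|S|)^{O(1)}$.
\end{enumerate}
\end{lemma}

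\begin{proof}
(1) The normal core $\Gamma_0$ of the subgroup has index at most $J!$, so it still maps onto $S$. If the kernel has $s$ conjugates under $\Gamma$, then the quotient of $\Gamma_0$ by their intersection is $S^s$. Take the image of $\Gamma$ in $\Aut(S^s)$.

(2) Such a group is determined by $s\leqslant J$ and a subgroup of order at most $J$ of $\Out(S)\wr\Sym(s)$. Moreover $|\Out(S)|\ll\log|S|$.

(3) Let $\diam$ denote the maximum of the diameter over all generating sets. By \eqref{eq:growth}, $\diam S=(\log|S|)^{O(1)}$. Schreier's lemma gives $\diam M\leqslant4\diam(N)\diam(M/N)$ for a proper non-trivial normal subgroup $N$ of $M$. Finally $M$ has $O(1)$ composition factors, each isomorphic to $S$ or of order at most $J$.
\end{proof}

\subsection{Intermediate groups}\label{se:inter}
Let $M$ be $J$-admissible of type $S$, and let $\varphi:F\to M$ be onto. Since $\mu(1)>0$, all non-trivial eigenvalues of the walk on $M$ have absolute value at most $1-c/(\diam M)^2$, where $c=c(\mu)>0$ (see \cite{DSC}). By Lemma \ref{le:adm}(3), there is $C_0$ such that
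\begin{equation}\label{eq:mix}
\max_{x\in M}\ \varphi_*\mu^{*t}(x)\leqslant2/|M|\qquad\text{for all }t\geqslant(\log|S|)^{C_0}.
\end{equation}

\begin{proposition}\label{prop:inter}
Let $r\geqslant k$ and $0<\theta\leqslant1/C_0$. The probability that $\Gamma_n$ has a $J$-admissible quotient of some type $S$ with $y<|S|\leqslant\exp(n^\theta)$ is $O(y^{-1/2})$. For $J=1$ it is $O(y^{k-r-2/3}/\log y)$.
\end{proposition}

\begin{proof}
An admissible group $M$ has trivial centre, so $F$ has at most $|M|^{k-1}$ normal subgroups with quotient $M$. By \eqref{eq:mix}, each contains all the relators with probability at most $(2/|M|)^r$. So $M$ is a quotient of $\Gamma_n$ with probability at most $2^r|S|^{k-r-1}$.

A simple group of Lie type over $\F_q$ has order $\gg q^3$. Hence $O(x^{1/3}/\log x)$ members of $\CS_\ell$ have order at most $x$. We conclude by summing over dyadic ranges of $|S|$, using Lemma \ref{le:adm}(2) when $J>1$.
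\end{proof}

\subsection{Cyclic quotients}\label{se:cyclic}
Write $R:=\langle\!\langle w_1,\dots,w_r\rangle\!\rangle$.

\begin{proposition}\label{prop:cyclic}
Let $r>k$, and let $N$ be a normal subgroup of finite index in $F$. Then
$$\lim_{y\to\infty}\limsup_{n\to\infty}\Prob\bigl(R\subset N\text{ and $N/R$ maps onto $\Z/p$ for some prime }p>y\bigr)=0.$$
\end{proposition}

\begin{proof}
Put $Q=F/N$ and $L=N/[N,N]\cong\Z^s$. If $R\subset N$, the abelianisation of $N/R$ is the quotient of $L$ by the $Q$-submodule generated by the $w_i$. Let $\mathcal Z\subset\mathbb A^{sr}_\Z$ be the determinantal subscheme of $r$-tuples whose $Q$-translates do not span. The event then says that $(w_1,\dots,w_r)$ lies in $L^r$ and reduces into $\mathcal Z$ modulo some $p>y$.

By Gasch\"utz's formula, $L\otimes\C\cong\C[Q]^{k-1}\oplus\C$. So an irreducible representation $W$ of dimension $v$ has multiplicity $a\leqslant kv$. A tuple generates the $W$-isotypic part exactly when the evaluation map $\operatorname{Hom}_Q(L\otimes\C,W)\to W^r$ is injective. The matrix of this map depends linearly on the tuple and can be any $rv\times a$ matrix. Injectivity therefore fails in codimension $rv-a+1\geqslant2$. Thus $\mathcal Z_\Q$ has codimension at least two. By Ekedahl's sieve \cite{Ek,Po}, the set $\mathcal B_y$ of points of $\Z^{sr}$ reducing into $\mathcal Z$ modulo some $p>y$ has upper density tending to $0$ as $y\to\infty$.

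The group $F/[N,N]$ has polynomial growth of degree $s$, and its word length on $L$ is comparable to a euclidean norm. By the Gaussian bound of \cite[Theorem 5.1]{HSC}, each point $x\in L^r$ has probability at most $Cn^{-sr/2}\exp(-\|x\|^2/Cn)$, where $C=C(N,\mu,r)$. The points with $\|x\|>B\sqrt n$ contribute an amount that tends to $0$ as $B\to\infty$, uniformly in $n$. In the limit $n\to\infty$, the other points of $\mathcal B_y$ contribute at most $O(B^{sr})$ times its upper density. Let $y\to\infty$ and then $B\to\infty$.
\end{proof}

\section{Very large groups and proofs of the main theorems}\label{se:large}
Throughout this section we assume Theorems \ref{thm:sieve} and \ref{thm:escape}. We combine them in \S\ref{se:verylarge}, and collect the three ranges in \S\ref{se:proofs}. In \S\ref{se:reduced} we pass to reduced words.

\subsection{Very large groups}\label{se:verylarge}

\begin{proposition}\label{prop:large}
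Let $r\geqslant k$, and let $\theta>0$ be small enough. The probability that $\Gamma_n$ has a $J$-admissible quotient of some type $S$ with $|S|>\exp(n^\theta)$ is $O(\exp(-n^{\theta/2}))$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. It suffices to consider the groups $M$ attached by Theorem \ref{thm:escape} to one fixed $G$. Put $g:=r\dim G$.

\textbf{Step I: the ring.} Let $B$ be the standard Borel subgroup of $G$, and let $B^+=B\rtimes\Pi$ be its normaliser in $H$. For each element of the Weyl group choose a representative $\omega\in G(\Z)$, and put
$$X_\omega:=B^+\times\omega B^+\omega^{-1}\times H^{k-2}.$$
Every automorphism of $G_K$ stabilises a Borel subgroup \cite[Theorem 7.2]{St}. By the Bruhat decomposition, any pair of Borel subgroups is conjugate to some $(B,\omega B\omega^{-1})$. So every homomorphism $F\to H(K)$ is conjugate under $G(K)$ to a point of some $X_\omega(K)$. Such a conjugation does not affect the conclusion of Theorem \ref{thm:escape}.

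Fix $\omega$, and let $A$ be the coordinate ring of $X_\omega$ over $\Z$. Since $\dim B\leqslant\dim G-1$,
$$\dim A\leqslant k\dim G-1\leqslant g-1=:e.$$
Let $\Lambda=F^r$ and $\nu=\mu^{\otimes r}$. Let $\rho:\Lambda\to H(A)^r\subset\SL_{dr}(A)$ be the tautological representation on each factor. Then $\gamma_n=(w_1,\dots,w_r)$. If a point $\varphi\in X_\omega(K)$ kills the relators, the kernel $\p$ of the corresponding map $A\to K$ satisfies $\rho_\p(\gamma_n)=1$.

\textbf{Step II: the coordinates.} Noether normalisation gives a finite map $H^r_\Q\to\mathbb A^g_\Q$, which we may define by integer polynomials. It stays finite modulo almost every prime. For each remaining prime, choose a finite map over $\F_p$ and lift its coefficients to $\Z$. We obtain finitely many tuples $\pi$, at least one of which is finite in any given characteristic. We may therefore fix $\pi$, and consider only the characteristics in which it is finite.

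\textbf{Step III: the sieve.} Let $\varphi\in X_\omega(K)$ map $F$ onto $M$, where $|S|>\exp(n^\theta)$, and let $\p$ be its prime. Put $m=\lfloor n/g\rfloor$. Let $a\in\Lambda$, and let $\Phi\neq0$ have degree at most $T$. Since $\pi$ is finite, the set
$$V=\{x\in H^r_K:\Phi(\pi(\rho_\p(a)x))=0\}$$
has dimension less than $g$. Its degree is $O(T)$. Let $c$ be as in Theorem \ref{thm:escape} and suppose that $\theta\leqslant c/2$. Then
$$\Prob(\rho_\p(\gamma_m)\in V)\ll T\exp(-cn^\theta).$$
For large $n$, the prime $\p$ is therefore $(m,T)$-diffuse with $T=\exp(cn^\theta/3)$. Theorem \ref{thm:sieve} now bounds the probability by $n^{O(1)}\exp(-c'n^\theta)$ for some $c'>0$. There are $O(1)$ choices of $(G,\omega,\pi)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:index} and \ref{thm:CL}}\label{se:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:index}]
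Both tail bounds are trivial for $y\leqslant\max(\ell,J!)$. For larger $y$ they follow from Lemma \ref{le:adm}(1) and Propositions \ref{prop:inter} and \ref{prop:large}, after replacing $\theta/2$ by $\theta$.

For fixed $y$, the natural map
$$F\longrightarrow\prod_{S\in\CS_\ell,\ |S|\leqslant y}S^{h(S)}$$
is onto \cite{Hall}, and the image of $\mu^{*n}$ tends to the uniform measure. The variable $N_S(\Gamma_n)$ counts the factors $S$ in which all relators vanish. So the variables with $|S|\leqslant y$ converge jointly to the stated binomial variables. By \eqref{eq:tail}, all the others vanish outside an event of probability $O(y^{-2/3})+o(1)$. The same holds for the limiting family, since $\sum_{|S|>y}h(S)|S|^{-r}\ll y^{-2/3}$. Letting $y\to\infty$ gives convergence in total variation. The convergence of this sum also makes the product in \eqref{eq:product} positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CL}]
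Call a simple group \emph{allowed} if it is cyclic or lies in $\CS_\ell$. We may assume that all composition factors of $Q$ are allowed. Let $\mathcal N$ be the finite set of normal subgroups of $F$ with quotient $Q$.

We claim that $\Gamma_n^{(\ell)}\cong Q$ if and only if some $N\in\mathcal N$ contains $R$ and $N/R$ has no allowed quotient. Indeed, let $R\subset N$. If $N/R$ maps onto an allowed group $S$, the core of the kernel gives a quotient of $\Gamma_n$ which is an extension of $Q$ by a non-trivial power of $S$. Conversely, suppose that a finite quotient of $\Gamma_n$ with allowed composition factors does not factor through $F/N$. Then the image of $N$ in it is normal and non-trivial, so it has an allowed quotient. This proves the claim. The same description applies to $\Gamma_\infty$.

Let $E$ be this event, and let $E_y$ be the larger event in which only allowed quotients of order at most $y$ are forbidden. The events $E_y$ decrease to $E$. Each depends only on the images of the relators in a fixed finite quotient of $F$, so its probability converges to its Haar probability. By Theorem \ref{thm:index} and Proposition \ref{prop:cyclic},
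$$\lim_{y\to\infty}\limsup_{n\to\infty}\Prob(E_y\smallsetminus E)=0.$$
This proves the convergence. For $Q=1$ the conditions at different simple groups are independent under Haar measure, and $r$ uniform vectors span $\F_p^k$ with probability $\prod_{i=r-k+1}^r(1-p^{-i})$.
\end{proof}

\subsection{Reduced words}\label{se:reduced}

\begin{corollary}
Theorem \ref{thm:index} remains true if the relators are independent uniformly random reduced words of length $n$.
\end{corollary}

\begin{proof}
Let $\lambda_j$ be uniform on reduced words of length $j$, and let $\mu$ be uniform on $\{1,x_i^{\pm1}\}$. Then $\mu^{*t}=\sum_{j\leqslant t}p_{t,j}\lambda_j$. The length of the walk has positive drift and changes by at most one at each step. So $p_{t,n}\gg1/n$ for some $t$ with $n\leqslant t\ll n$. Proposition \ref{prop:large} at time $t$ therefore applies to $\lambda_n$, at the cost of a factor $O(n^r)$.

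Now let $|S|\leqslant\exp(t^\theta)$ and $t_0=\lceil(\log|S|)^{C_0}\rceil$. If $\theta$ is small and $n$ is large, then $t_0\leqslant n$. Some $j\leqslant t_0$ has $p_{t_0,j}\geqslant1/(t_0+1)$. We have $\lambda_n\leqslant\frac43\lambda_{n-j}*\lambda_j$, so \eqref{eq:mix} gives $\varphi_*\lambda_n(1)\ll t_0/|M|$. The bound $O(y^{-1/2})$ in Proposition \ref{prop:inter} absorbs this logarithmic loss.
\end{proof}

\section{The geometric sieve over finitely generated rings}\label{se:sieve}
We now prove Theorem \ref{thm:sieve}. In \S\ref{se:sizes} we measure elements and primes of $A$. In \S\ref{se:lemmas} we give three elementary lemmas, and in \S\ref{se:induction} we carry out the induction. Implied constants depend only on the data of the theorem. Only prime ideals matter, so we may assume that $A$ is reduced.

\subsection{Sizes of elements and of primes}\label{se:sizes}
Write $A$ as a quotient of $\Z[X_1,\dots,X_s]$. Let $A_D$ be the image of the set of polynomials of degree at most $D$ whose coefficients have absolute sum at most $2^D$. Then $A_DA_{D'}\subset A_{D+D'}$, and a sum of $t$ elements of $A_D$ lies in $A_{D+\log_2t}$.

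\begin{lemma}\label{le:size}
Let $D\geqslant1$ be an integer.
\begin{enumerate}
\item We have $\log|A_D|\ll D^e$.
\item There is a function $\Delta:\Spec A\to[1,\infty)$, independent of $D$, such that for every prime $\q$ and every $f\in A_D\smallsetminus\q$,
$$\sum_{\q'}\Delta(\q')\leqslant2D\,\Delta(\q),$$
where $\q'$ runs over the primes minimal over $\q+(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $A$ embeds in the product of its quotients by minimal primes, so we may assume that it is a domain. In characteristic $p$, the set $A_D$ spans an $\F_p$-space of dimension $O(D^e)$. In characteristic zero, some localisation $A[1/b]$ is a finite module over a polynomial ring $\Z[1/b][y_1,\dots,y_{e'}]$ with $e'\leqslant e-1$. Fix generators $v_1=1,v_2,\dots$ of this module, and matrices for multiplication by the $X_i$. Every element of $A_D$ then has the form $b^{-CD}\sum_jP_j(y)v_j$. Here $C$ is a fixed integer, and the $P_j$ are integer polynomials of degree and logarithmic height $O(D)$. There are $\exp(O(D^{e'+1}))$ such expressions.

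(2) This is the arithmetic B\'ezout inequality. Let $\operatorname{ht}$ be the height of cycles on $\mathbb P^s_\Z$ attached to $\mathcal O(1)$ with the Fubini--Study metric. By \cite[\S3.2]{BGS}, it is additive and non-negative on effective cycles, and $\operatorname{ht}(Z)=\deg Z\cdot\log p$ for a cycle $Z$ over $\F_p$. Moreover, if $Z$ is integral and $P$ is an integer form of degree $D$ not vanishing on $Z$, then
$$\operatorname{ht}(Z\cdot\operatorname{div}P)\leqslant D\operatorname{ht}(Z)+\deg Z_\Q\cdot\log\sup\|P\|.$$
Put $\Delta(Z)=\deg Z_\Q+\operatorname{ht}(Z)/\log2$. Define $\Delta(\q)=\Delta(Z)$, where $Z$ is the closure of $\Spec A/\q$ in $\mathbb P^s_\Z$. Then $\Delta(\q)\geqslant1$. Homogenise a representative of $f$ to a form $P$ of degree $D$ with $\sup\|P\|\leqslant2^D$. The effective cycle $Z\cdot\operatorname{div}P$ contains the closure of each $\q'$ as a component. Its generic degree is at most $D\deg Z_\Q$, so $\Delta(Z\cdot\operatorname{div}P)\leqslant2D\Delta(Z)$.
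\end{proof}

\subsection{Interpolation and sampling}\label{se:lemmas}
The first lemma is a form of Siegel's lemma that is uniform in $\q$.

\begin{lemma}\label{le:siegel}
Let $\q$ be a prime of $A$, let $\delta\geqslant2$ and $h\geqslant1$ be integers, and put $L=\lfloor\delta^g/2\rfloor$. There is an integer $D$, depending only on $\delta$ and $h$, with $\delta h\leqslant D\ll\delta h\log(\delta h)$ and the following property. For any $y_1,\dots,y_L\in(A_h)^g$, there is $\Phi\in A[Y_1,\dots,Y_g]$, of degree less than $\delta$ in each variable and non-zero modulo $\q$, such that
$$\Phi(y_i)\in\q\quad(1\leqslant i\leqslant L),\qquad\Phi\bigl((A_h)^g\bigr)\subset A_D.$$
\end{lemma}

\begin{proof}
Put $E=2g\delta h$. A polynomial of degree less than $\delta$ in each variable, with coefficients in $A_{bE}$, maps $(A_h)^g$ into $A_{(b+1)E}$. Let $\exp(l_b)$ be the size of the image of $A_{bE}$ in $A/\q$. Then $\log2\leqslant l_b\ll(bE)^e$. Hence $l_{b+1}<2l_b$ for some $b$ with $1\leqslant b\ll\log E$.

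Modulo $\q$ there are $\exp(\delta^gl_b)$ such polynomials. They take at most $\exp(Ll_{b+1})$ vectors of values at the $y_i$, and this number is smaller. Let $\Phi$ be the difference of two that are distinct modulo $\q$ and have the same values. It maps $(A_h)^g$ into $A_{(b+1)E+1}$.
\end{proof}

\begin{lemma}\label{le:isolated}
Let $I_0,\dots,I_L$ be ideals of $A$. Call an index $i$ \emph{isolated} if some $f_i\in A_D$ lies outside $I_i$ but lies in every $I_j$ with $j\neq i$. Then the number of isolated indices is $O((D+\log(L+1))^e)$.
\end{lemma}

\begin{proof}
The sums of the $f_i$ over sets of isolated indices are pairwise distinct. Indeed, if two sets differ at $i$, the two sums differ by $\pm f_i$ modulo $I_i$. All these sums lie in $A_{D+\log_2(L+1)}$, and Lemma \ref{le:size}(1) applies.
\end{proof}

\begin{lemma}\label{le:generic}
If $\q\subset\p$ are primes and $\p$ is $(m,T)$-diffuse, then so is $\q$.
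\end{lemma}

\begin{proof}
Suppose that a non-zero polynomial of degree at most $T$ over $k(\q)$ vanishes at $\pi(\rho_\q(a\gamma))$ for all $\gamma$ in a finite set $\Omega$. Form the matrix over $A/\q$ whose columns are the values of the monomials of degree at most $T$ at these points. Its columns are dependent over $k(\q)$. Rank does not increase under specialisation, so they are dependent over $k(\p)$. Hence $\nu^{*m}(\Omega)\leqslant1/T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}\label{se:induction}
Fix $m,T,n$, and write \emph{diffuse} for $(m,T)$-diffuse. We may assume that $T$ is large. Let $B_t$ be the set of products of at most $t$ elements of the support of $\nu$. There is an integer $h\ll n$ such that $\pi(\rho(\gamma^{\pm1}))\in(A_h)^g$ for all $\gamma\in B_n$. For $0\leqslant j\leqslant e$, put
$$\varepsilon_j:=\sup_{\q,\,a}\ \frac1{\Delta(\q)}\,\Prob\bigl(\rho_\p(a\gamma_{(j+1)m})=1\text{ for some diffuse }\p\supset\q\bigr),$$
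where $\q$ runs over the primes with $\dim A/\q\leqslant j$, and $a$ runs over $B_{n-(j+1)m}$. We shall prove that
\begin{equation}\label{eq:claim}
\varepsilon_j\ll n^{O(1)}T^{-6^{-j}}.
\end{equation}
The theorem follows from the case $j=e$, by conditioning on the first $n-(e+1)m$ steps and summing over the minimal primes of $A$.

If $j=0$, then $\p=\q$. Testing against $\Phi=Y_1-\pi_1(1)$ gives $\varepsilon_0\leqslant1/T$.

Now let $j\geqslant1$, and fix $\q$ and $a$. By Lemma \ref{le:generic} we may assume that $\q$ is diffuse. For each pair $(u,v)\in\Lambda^2$, choose a diffuse prime $\p(u,v)\supset\q$ modulo which $\rho(auv)=1$, if there is one. Otherwise put $\p(u,v)=A$.

Let $\delta$ be an integer with $2\leqslant\delta\leqslant T/g$, and take $L$ and $D$ from Lemma \ref{le:siegel}. Let $u,v_0,\dots,v_L$ be independent, where $u$ has law $\nu^{*m}$ and each $v_i$ has law $\nu^{*jm}$. Put $\p_i=\p(u,v_i)$. We have to bound $\Prob(\p_0\neq A)$.

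Apply Lemma \ref{le:siegel} to the points $y_i=\pi(\rho(v_i^{-1}))$ for $1\leqslant i\leqslant L$. This gives a polynomial $\Phi$, which we choose as a function of $v_1,\dots,v_L$ only. Put
$$f:=\Phi(\pi(\rho(au)))\in A_D.$$
For $1\leqslant i\leqslant L$ we have $\rho(au)\equiv\rho(v_i^{-1})$ modulo $\p_i$, and therefore $f\in\p_i$. If $\p_0\neq A$, one of the following three cases occurs.

\textbf{Case 1: $f\in\q$.} The polynomial $\Phi$ is independent of $u$, is non-zero modulo $\q$, and has degree at most $T$. Since $\q$ is diffuse, this case has probability at most $1/T$.

\textbf{Case 2: $f\notin\p_0$.} The index $0$ is then isolated for $(\p_0,\dots,\p_L)$. The law of this tuple is invariant under permutations, and $\log(L+1)\ll D$. By Lemma \ref{le:isolated}, this case has probability $O(D^e/\delta^g)$.

\textbf{Case 3: $f\in\p_0\smallsetminus\q$.} The prime $\p_0$ then contains a prime $\q'$ minimal over $\q+(f)$, and $\dim A/\q'\leqslant j-1$. Condition on $u,v_1,\dots,v_L$. This fixes the primes $\q'$ and the element $au\in B_{n-jm}$, while $v_0$ keeps its law. By Lemma \ref{le:size}(2), this case has probability at most
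$$\sum_{\q'}\Delta(\q')\,\varepsilon_{j-1}\leqslant2D\,\Delta(\q)\,\varepsilon_{j-1}.$$

We have $D\ll(\delta n)^{1+1/(2e)}$ and $g\geqslant e+1$. Adding the three cases, we obtain
$$\varepsilon_j\ll\frac1T+\frac{D^e}{\delta^g}+D\,\varepsilon_{j-1}\ll n^{e+1}\bigl(\delta^{-1/2}+\delta^2\varepsilon_{j-1}\bigr).$$
Suppose that $\varepsilon_{j-1}\ll n^{O(1)}T^{-c}$ with $0<c\leqslant1$. The choice $\delta=\lfloor T^{c/3}\rfloor$ gives $\varepsilon_j\ll n^{O(1)}T^{-c/6}$. This proves \eqref{eq:claim}.\qed

\section{Non-concentration in finite groups of Lie type}\label{se:escape}
It remains to prove Theorem \ref{thm:escape}. Let $K$ be algebraically closed, and let $G\subset\SL_{d,K}$ be a closed connected subgroup. We call a set $\Omega\subset\SL_d(K)$ \emph{$D$-dense in $G$} if every polynomial of degree at most $D$ that vanishes on $\Omega\cap G$ vanishes on $G$.

In \S\ref{se:finite} we embed $M$ so that it is $|S|^c$-dense. In \S\ref{se:balls} we show that short words are already dense. In \S\ref{se:walks} we turn this into a bound for the walk, and in \S\ref{se:end} we conclude.

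\subsection{Density of the finite group}\label{se:finite}
Let $G\subset\SL_d$ be a fixed split adjoint semisimple group over $\Z$. We write $x_\alpha$ for its root subgroups and $U,U^-$ for the standard maximal unipotent subgroups. The next lemma is a variant of the Schwartz--Zippel estimates in \cite[\S5]{BGGT}.

\begin{lemma}\label{le:grid}
Let $K=\overline\F_p$. Let $\sigma$ be an endomorphism of $G_K$ with $\sigma(x_\alpha(t))=x_{\alpha'}(c_\alpha t^{q_\alpha})$ for all roots $\alpha$. Here $\alpha\mapsto\alpha'$ is a permutation preserving the positive roots, $c_\alpha\in K^\times$, and each $q_\alpha$ is a power of $p$ with $q_\alpha\geqslant q>1$. Then $\langle U^\sigma,(U^-)^\sigma\rangle$ is $cq$-dense in $G$, where $c=c(G)>0$.
\end{lemma}

\begin{proof}
Call a non-zero polynomial \emph{small} if it has degree less than $q$ in each variable. Let $U=U_0\supset U_1\supset\cdots$ be the derived series. Each term is stable under the maximal torus and under $\sigma$, so it is a product of root subgroups. Let $\Psi_i$ be the set of roots that occur in $U_i$ but not in $U_{i+1}$. We use root coordinates on $U$, with the factors ordered by increasing $i$. Then $U_i/U_{i+1}=K^{\Psi_i}$.

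The fixed set $E_i$ of $\sigma$ in $K^{\Psi_i}$ is a product over the cycles of $\alpha\mapsto\alpha'$. Up to rescaling coordinates, a cycle with exponents $q_1,\dots,q_s$ contributes the set
$$\{(t,t^{q_1},\dots,t^{q_1\cdots q_{s-1}}):t^{q_1\cdots q_s}=t\}.$$
Under this substitution a small polynomial becomes a non-zero polynomial in $t$ of degree less than $q_1\cdots q_s$. Hence no small polynomial vanishes on $E_i$, or on a translate of $E_i$.

By the Lang--Steinberg theorem \cite[Theorem 10.1]{St}, the map $U_i^\sigma\to E_i$ is onto. Right multiplication by $U_i^\sigma$ fixes the coordinates of levels below $i$, and translates those of level $i$ by any element of $E_i$. Choosing coordinates level by level, we see that no small polynomial vanishes on $U^\sigma$. The same holds for $(U^-)^\sigma$.

Finally, the product map $(U\times U^-)^{\dim G}\to G$ is dominant and has bounded degree in each coordinate. So a polynomial of degree at most $cq$ that is non-zero on $G$ pulls back to a small polynomial.
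\end{proof}

\begin{proposition}\label{prop:embed}
Let $M$ be $J$-admissible of type $S$, with $S$ of characteristic $p$ and $|S|$ large enough. Put $K=\overline\F_p$. There are a split adjoint simple group $G_0$ of rank at most $\ell$, a power $G=G_0^u$ with $u\leqslant J^2$, and an embedding $M\subset H(K)$ with the following properties. The subgroup $S^s$ lies in $G(K)$, it is $|S|^c$-dense in $G$ for some $c=c(\ell,J)>0$, and its image in each simple factor is isomorphic to $S$.
\end{proposition}

\begin{proof}
We use the standard description of $S$ and $\Aut(S)$ from \cite[\S\S1.15, 2.2, 2.5]{GLS}. Let $\psi$ be the $p$-th power Frobenius of $G_0$. There is one exception: for $B_2$ and $F_4$ with $p=2$, and for $G_2$ with $p=3$, let $\psi$ be the special isogeny whose square is the Frobenius. Then $S=\langle U^\sigma,(U^-)^\sigma\rangle$ with $\sigma=\tau\psi^f$, where $\tau$ is a possibly trivial diagram automorphism commuting with $\psi$. The group $\mathcal A=\Aut(G_{0,K})\rtimes\langle\psi\rangle$ acts on $G_0(K)$, and restriction identifies $\Aut(S)$ with $C_{\mathcal A}(\sigma)/\langle\sigma\rangle$.

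Let $P\subset\Aut(S)$ be the group induced on one factor of $S^s$ by its stabiliser in $M$. Then $[P:S]\leqslant J$, and $M$ embeds in $P\wr\Sym(s)$ with $S^s$ mapping onto $S^s$. We now make the field automorphisms in $P$ algebraic.

Let $\widetilde P\subset C_{\mathcal A}(\sigma)$ be the preimage of $P$. Its image in $\langle\psi\rangle=\Z$ is $a\Z$, where $f=at$ and $t\leqslant[P:S]\leqslant J$. Put
$$G_1:=\{(y_i)_{i\in\Z}\in G_0^{\Z}:y_{i+t}=\tau^{-1}y_i\}\cong G_0^t.$$
If $\beta\in\widetilde P$ has image $aj$, define
$$(\beta y)_i:=\bigl(\psi^{ai}\beta\psi^{-a(i+j)}\bigr)(y_{i+j}).$$
The element in brackets has image $0$ in $\Z$, so it is an algebraic automorphism of $G_0$. Since $\psi^{at}=\tau^{-1}\sigma$ and $\beta$ commutes with $\sigma$, the formula preserves $G_1$. It defines an action of $\widetilde P$ in which $\sigma$ acts trivially. An element $x\in S$ acts as conjugation by $\iota(x):=(\psi^{ai}x)_i$. The resulting map $P\to\Aut(G_{1,K})$ is injective on the socle $S$, and hence on $P$. With $G=G_1^s$ we obtain $M\subset H(K)$, and $S^s$ maps to $\iota(S)^s$.

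The endomorphism $(\sigma_1y)_i:=\psi^a(y_{i-1})$ of $G_1$ has as fixed points the sequences $(\psi^{ai}x)_i$ with $x\in G_0^\sigma$. So its fixed points in the two standard maximal unipotent subgroups generate $\iota(S)$. Let $\sigma_1$ act on each factor of $G=G_1^s$. Lemma \ref{le:grid} applies with $q=p^a$, or with $q=p^{\lfloor a/2\rfloor}$ in the exceptional cases, where $p\leqslant3$. Since $|S|\leqslant p^{O(f)}\leqslant p^{O(a)}$, the integer $q$ exceeds a fixed positive power of $|S|$ once $|S|$ is large.
\end{proof}

\subsection{Density of short words}\label{se:balls}
The following argument begins as in the zero estimate of Masser and W\"ustholz \cite{MW}.

\begin{proposition}\label{prop:balls}
Let $G$ be as in \S\ref{se:finite}. There is $C=C(G,\ell)$ with the following property. Let $D\geqslant3$, and let $X\subset G(K)$ be a finite symmetric set containing $1$. Assume that $\langle X\rangle$ is $D^C$-dense in $G$, and that its image in each simple factor is a finite simple group of Lie type of rank at most $\ell$. Then $X^b$ is $D$-dense in $G$ for all $b\geqslant C(\log D)^C$.
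\end{proposition}

\begin{proof}
Put $g=\dim G$. The constants $O(1)$ below do not depend on $C$. Suppose that $b>g$, and that a polynomial $f$ of degree at most $D$ vanishes on $X^{gb}$ but not on $G$. It suffices to show that $b\ll(\log D)^{O(1)}$.

\textbf{Step I.} For $0\leqslant j\leqslant g$, let
$$V_j:=\{z\in G:f(xz)=0\text{ for all }x\in X^{jb}\}.$$
These sets decrease, contain $1$, and have dimension less than $g$ and degree $D^{O(1)}$. So $\dim V_j=\dim V_{j+1}$ for some $j<g$. Let $W$ be a component of $V_{j+1}$ of this dimension. For each $x\in X^b$, the translate $xW$ lies in $V_j$, and is therefore a component of $V_j$. Thus $X^b$ meets only $D^{O(1)}$ left cosets of the proper closed subgroup
$$L_0:=\{z\in G:zW=W\}.$$
This subgroup is cut out in $G$ by polynomials of degree at most $\deg W=D^{O(1)}$. Hence every intersection of conjugates of $L_0$ has degree $D^{O(1)}$.

\textbf{Step II.} Put $L_j=\bigcap_{x\in X^j}xL_0x^{-1}$. Again $\dim L_j=\dim L_{j+1}$ for some $j<g$. Since $L_{j+1}=\bigcap_{x\in X}xL_jx^{-1}$, the identity component $L$ of $L_j$ is normalised by $X$.

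By counting dimensions, $L$ is also the identity component of an intersection $L'$ of at most $g$ of the conjugates $xL_0x^{-1}$ with $x\in X^j$. The set $X^{b-g}$ meets $D^{O(1)}$ left cosets of each of these conjugates, and therefore of $L'$. As $[L':L]\leqslant\deg L'=D^{O(1)}$, it meets $D^{O(1)}$ cosets of $L$.

\textbf{Step III.} The normaliser of $L$ in $G$ is cut out by polynomials of degree at most $d\deg L=D^{O(1)}$, and it contains $\langle X\rangle$. If $C$ is large, it must be $G$. So $L$ is a proper connected normal subgroup, and it is killed by the projection $\operatorname{pr}$ to some simple factor. Consequently
\begin{equation}\label{eq:few}
|\operatorname{pr}(X)^{b-g}|\leqslant D^{O(1)}.
\end{equation}
The projection is given by polynomials of bounded degree, so $\operatorname{pr}\langle X\rangle$ is $cD^C$-dense in that factor for some $c=c(G)>0$. Any $t$ points are killed by a product of $t$ linear polynomials that is non-zero on the factor. Hence $|\operatorname{pr}\langle X\rangle|>cD^C$, which exceeds the bound in \eqref{eq:few} if $C$ is large. Comparing \eqref{eq:few} with \eqref{eq:growth} gives $b\ll(\log D)^{O(1)}$.
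\end{proof}

\subsection{From density to non-concentration}\label{se:walks}
We combine an isoperimetric argument in the manner of Coulhon and Saloff-Coste \cite{CSC} with an induction on dimension in the manner of Larsen and Pink \cite{LP}.

\begin{proposition}\label{prop:walk}
Let $\nu$ be a symmetric probability measure on $\SL_d(K)$ with finite support $X\ni1$ and all atoms at least $\kappa$. Assume that $X^b$ is $D$-dense in a closed connected subgroup $G$ of dimension $g$, where $D\geqslant1$. For $t\geqslant1$, put
$$\eta:=32D^{-1/2}+\exp(-\kappa^2t/b^2).$$
Then $\nu^{*m}(V)\leqslant2\eta^{2^{-g}}\deg V$ for all $m\geqslant gt$ and all closed $V\subset\SL_{d,K}$ with $\dim V<g$.
\end{proposition}

\begin{proof}
We may assume that $\eta\leqslant1$. Let $V$ be irreducible with $\dim V<g$, and let $u,u'$ be independent with law $\nu^{*t}$. We first show that
\begin{equation}\label{eq:return}
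\Prob(uV=u'V)\leqslant\eta\deg V.
\end{equation}
This is trivial if $\deg V>D$. Otherwise put $a=\lfloor(D/\deg V)^{1/2}\rfloor\geqslant1$.

Let $\Omega$ be a set of at most $a$ left translates of $V$. We claim that $x\Omega\cap\Omega=\varnothing$ for some $x\in X^b$. Indeed, let $V_1,V_2\in\Omega$ and pick $z\in V_1$. If $xV_1=V_2$, then $x\in V_2z^{-1}$. This variety does not contain $G$, so it is killed by a polynomial of degree at most $\deg V$ that is non-zero on $G$. The product of these polynomials over all pairs has degree at most $D$ and is non-zero on $G$. By density it is non-zero at some $x\in X^b$, which proves the claim.

Let $\phi$ be a finitely supported probability distribution on the translates of $V$ with $\|\phi\|^2\geqslant16/a$, where $\|\cdot\|$ is the $\ell^2$-norm. Let $\Omega$ carry its $a$ largest values, or be its support if that is smaller. Outside $\Omega$ we have $\phi\leqslant1/a$, so the restriction of $\phi$ to the complement has norm at most $\|\phi\|/4$. For $x$ as in the claim, $\langle x\phi,\phi\rangle\leqslant\|\phi\|^2/2$, and so $\|x\phi-\phi\|\geqslant\|\phi\|$. Hence $\|s\phi-\phi\|\geqslant\|\phi\|/b$ for some $s\in X$. It follows that
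$$\|\nu*\phi\|^2=\|\phi\|^2-\tfrac12\sum_{s,s'}\nu(s)\nu(s')\|s\phi-s'\phi\|^2\leqslant(1-\kappa^2/b^2)\|\phi\|^2.$$
Convolution never increases the norm. Starting from the point mass at $V$, we find that the left side of \eqref{eq:return} is at most $\max(16/a,\exp(-\kappa^2t/b^2))$. This proves \eqref{eq:return}.

For $0\leqslant j<g$, let $\alpha_j$ be the supremum of $\nu^{*m}(V)/\deg V$ over irreducible $V$ of dimension at most $j$ and $m\geqslant(j+1)t$. Put $\alpha_{-1}=0$. Let $v$ have law $\nu^{*(m-t)}$ and be independent of $u,u'$. By Cauchy--Schwarz,
$$\nu^{*m}(V)^2\leqslant\Prob(v\in u^{-1}V\cap u'^{-1}V)\leqslant\eta\deg V+\alpha_{j-1}(\deg V)^2.$$
For the last step we used \eqref{eq:return} and the symmetry of $\nu$ when the two translates coincide, and B\'ezout's inequality when they do not. Thus $\alpha_j^2\leqslant\eta+\alpha_{j-1}$. By induction, $\alpha_j\leqslant2\eta^{2^{-j-1}}$. It remains to sum over the components of $V$.
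\end{proof}

\subsection{Proof of Theorem \ref{thm:escape}}\label{se:end}
Take the embedding of Proposition \ref{prop:embed}; only finitely many groups $G$ occur. Let $c_1$ be the exponent given there, let $C\geqslant1$ be as in Proposition \ref{prop:balls}, and put
$$D:=\min\bigl(|S|^{c_1/C},\exp(m^{1/(4C)})\bigr).$$
We may assume that $m$ and $D$ are large, since otherwise the bound is trivial.

The subgroup $\varphi^{-1}(S^s)$ has index at most $J$ in $F$, so it is generated by its elements in $\Sigma^{2J}$. Apply Proposition \ref{prop:balls} to $X=\varphi(\Sigma^{2J})\cap S^s$. We find that $\varphi(\Sigma^b)$ is $D$-dense in $G$ for some $b\ll m^{1/4}$. Treating one block at a time, we see that the $r$-fold Cartesian power of $\varphi(\Sigma^b)$ is $D$-dense in $G^r$.

Now apply Proposition \ref{prop:walk} to the group $G^r$ and the measure $(\varphi_*\mu)^{\otimes r}$, with $g=r\dim G$ and $t=\lfloor m/g\rfloor$. The atoms of this measure are $\gg1$, and $t/b^2\gg m^{1/2}$. Hence $\eta\ll D^{-1/2}$. The probability in the theorem is therefore
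$$\ll D^{-2^{-g-1}}\deg V\ll\bigl(|S|^{-c}+\exp(-m^c)\bigr)\deg V$$
for a suitable $c>0$.\qed

\end{document}
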